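\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textbf{#1}}}
\allowdisplaybreaks

\title[Failure of vanishing viscosity selection]{Failure of vanishing viscosity selection for strong planar shocks of the 2D compressible Euler equations}
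\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Planar shock data for the 2D compressible Euler equations admit infinitely many entropy solutions, and one hopes that physical viscosity singles out the shock. Chen, Cheng, Vasseur and Wang confirmed this for weak shocks when the transverse perturbation is exponentially small in the viscosity. We show that for strong shocks the selection fails if the data are only assumed to converge strongly. Let $p=\rho^\gamma$ with $1<\gamma\le2$, and take any shock with a large compression ratio; for shallow water a ratio of at least $14$ suffices. We construct uniformly bounded smooth solutions of the unforced Navier--Stokes equations in $\R\times\T$ whose data converge to the shock in uniformly local $L^2$, but whose densities converge to a Lipschitz self-similar profile. No energy is dissipated in the limit: the two sides of the shock pass through each other as thin jets. The main step is to approximate hydrostatic flows by exact Euler flows in a thin channel without any stability assumption at the scale of the channel. It rests on a Hilbert transform along particle trajectories and on the absence of conjugate points.
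\end{abstract}
\maketitle

\section{Introduction}
We study a viscous barotropic gas on $\R\times\T$, $\T=\R/\mathbb Z$, governed by
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\rho_t+\dv(\rho u)=0,\\[1mm]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)=\dv(2\nu\mu(\rho)\mathbb Du)+\nabla(\nu\lambda(\rho)\dv u).
\end{array}\right.
\end{equation}
Here $\mathbb Du$ is the symmetric gradient, $p(\rho)=\rho^\gamma$ with $\gamma\in(1,2]$, and $\mu,\lambda$ are smooth on $(0,\infty)$ with $\mu>0$ and $\mu+\lambda\ge0$. This covers constant viscosities, and also the viscous shallow water system $\gamma=2$, $\mu=\rho$, $\lambda=0$. For $\nu=0$ we have the Euler equations
\begin{equation}\label{Euler}
\rho_t+\dv(\rho u)=0,\qquad(\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)=0 .
\end{equation}
Let $c=\sqrt{p'(\rho)}$ be the sound speed, and consider the Riemann data
\begin{equation}\label{data}
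(\hat\rho,\hat u)(x_1)=(\rho_\pm,u_\pm,0)\quad\text{for }\pm x_1>0,\qquad\rho_\pm>0,\quad c_\pm=c(\rho_\pm).
\end{equation}
They generate a single entropy shock $(\hat\rho,\hat u)(x_1-\sigma t)$ exactly when
\begin{equation}\label{RH}
u_--u_+=\sqrt{(p(\rho_+)-p(\rho_-))(\rho_-^{-1}-\rho_+^{-1})}>0 .
\end{equation}

This shock is uniformly stable in the sense of Majda \cite{Maj}. Nevertheless it is one of infinitely many entropy solutions with the same data, by the convex integration results of Chiodaroli, De Lellis and Kreml \cite{CDK} and of Markfelder and Klingenberg \cite{MK}. The selection problem asks whether solutions of \eqref{NS} whose data converge to \eqref{data} must converge to the shock as $\nu\to0+$.

In one dimension they do. For degenerate viscosities this was proved by Kang and Vasseur \cite{KV} for weak shocks, and recently by Mei and Yuan \cite{MY} for all strengths. In several dimensions the positive results restrict the data. Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} construct particular viscous approximations under an Evans function condition. Wang \cite{Wang} treats weak shocks of the heat-conducting system, with perturbations that are small at the viscous scale. Chen, Cheng, Vasseur and Wang \cite{CCVW} obtain a selection theorem for weak shocks among weak solutions of \eqref{NS} with $\mu=\rho$, $\lambda=0$. They allow a large planar perturbation, but require the transverse one to be of size $\exp(-C\nu^{-j})$.

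There is numerical evidence that some restriction is needed. Elling \cite{Ell} observed that a thin filament ahead of a plane shock triggers a growing ``carbuncle'', and conjectured that such patterns are entropy solutions rather than artifacts. We know of no rigorous result in this direction for smooth viscous flows. In this paper we answer the selection problem in the negative for all sufficiently strong shocks. We use no external force and no convex integration.

\subsection{Main results}
The shock will be replaced by two streams, with densities $n_1,n_2$ and velocities $v_1,v_2$, which share one pressure:
\begin{equation}\label{two}
\partial_tn_i+\partial_{x_1}(n_iv_i)=0,\qquad\partial_tv_i+v_i\partial_{x_1}v_i+\partial_{x_1}h(n_1+n_2)=0,\qquad i=1,2 .
\end{equation}
Here $h(\rho)=c(\rho)^2/(\gamma-1)$ is the enthalpy. We write $\|f\|_{L^2_{\rm ul}}=\sup_{a\in\R}\|f\|_{L^2(\{a<x_1<a+1\})}$. The first theorem says that an arbitrarily small perturbation in this norm removes the shock for an arbitrarily long time.

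\begin{theorem}\label{thm1}
For each $\gamma\in(1,2]$ there is $M_\gamma>0$, with $M_2=2$, such that the following holds whenever
\begin{equation}\label{strong}
u_--u_+>M_\gamma(c_-+c_+).
\end{equation}
System \eqref{two} has a solution $(n_i,v_i)(x_1/t)$ with Lipschitz profiles, $n_i\ge0$, $v_1>v_2$, and
\[
(n_1,v_1,n_2)=(\rho_-,u_-,0)\ \text{near }-\infty,\qquad(n_2,v_2,n_1)=(\rho_+,u_+,0)\ \text{near }+\infty .
\]
Its total density $\bar\rho=n_1+n_2$ is positive, and $\max\bar\rho>\max(\rho_-,\rho_+)$. Further, there are $C^\infty$ solutions $(\rho^k,u^k)$ of \eqref{Euler} on $[0,k]\times\R\times\T$ with the following properties as $k\to\infty$.
\begin{enumerate}
\item[(i)] $C^{-1}\le\rho^k\le C$ and $|u^k|\le C$, with $C$ independent of $k$.
\item[(ii)] The initial data equal $(\hat\rho,\hat u)$ outside a compact set, and converge to $(\hat\rho,\hat u)$ in $L^2_{\rm ul}$.
\item[(iii)] $\rho^k\to\bar\rho(x_1/t)$ and $u_2^k\to0$, uniformly in $x$ and locally uniformly in $t>0$. For every $t>0$ and every continuous $F$,
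\[
\rho^kF(u^k_1)(t,\cdot)\stackrel{*}{\rightharpoonup}\big(n_1F(v_1)+n_2F(v_2)\big)(x_1/t)\quad\text{in }L^\infty(\R\times\T).
\]
\end{enumerate}
\end{theorem}

The second theorem concerns the vanishing viscosity limit.

\begin{theorem}\label{thm2}
Assume \eqref{strong}. For all small $\nu>0$ there is a $C^\infty$ solution $(\rho^\nu,u^\nu)$ of \eqref{NS} on $[0,T_\nu]\times\R\times\T$, with $T_\nu\to\infty$, such that {\rm(i)--(iii)} hold as $\nu\to0+$, and
\begin{equation}\label{nodiss}
\nu\int_0^{T_\nu}\!\!\int_{\R\times\T}|\nabla u^\nu|^2\,dx\,dt+\nu\|\nabla\rho^\nu(0)\|_{L^2}\to0 .
\end{equation}
In particular, there are $c_*,R_*>0$ such that for every $t>0$,
\begin{equation}\label{gap}
\lim_{\nu\to0+}\int_{\{|x_1|<R_*t\}}\operatorname{dist}\big(\rho^\nu(t,x),\{\rho_-,\rho_+\}\big)^2dx=c_*t .
\end{equation}
Thus these solutions do not approach the planar shock, even after a shift depending on $(\nu,t,x_2)$.
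\end{theorem}

\begin{remark}
For a shock with compression ratio $r>1$, \eqref{RH} gives $(u_--u_+)^2=\gamma^{-1}(r-1)(1-r^{-\gamma})\max c_\pm^2$. So \eqref{strong} holds for large $r$. For $\gamma=2$ it reads $(\sqrt r-1)^2(r+1)>8r$, which is true for $r\ge14$. The viscous shock profiles converge to the planar shock, so the same limiting data have two different inviscid limits. The new limit has Reynolds stress $n_1n_2(v_1-v_2)^2/\bar\rho$. Both theorems extend to $\R\times\T^{d-1}$ by adding dummy variables.
\end{remark}

\begin{remark}
The result has three limitations. It says nothing about weak shocks, so it does not contradict \cite{CCVW}. The viscosity is very small compared with the width of the jets, and we give no rate. Finally, the support of the perturbation grows as $\nu\to0$. Its relative entropy is finite and tends to zero per unit length, but we do not claim that the total tends to zero.
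\end{remark}

Section~\ref{s:ideas} describes the method. Section~\ref{s:hydro} constructs hydrostatic flows, and Section~\ref{s:thin} turns them into exact Euler flows. The two theorems are proved in Section~\ref{s:limit}. Three technical arguments are placed in the appendices.

\section{Ideas of the proof}\label{s:ideas}

\step{Replacing the shock by two streams.}
We work in a channel $0<x_2<\eps$ with slip walls, and fill $\R\times\T$ by reflection at the end. Put $x=x_1$, $y=x_2/\eps$, $u=(U,\eps V)$, $W=(h,U,V)$ and $\kappa=c^{-2}$. On $\Omega=\R\times(0,1)$, system \eqref{Euler} becomes
\begin{equation}\label{thin}
\cE(W):=\big(\kappa Dh+U_x+V_y,\ \ DU+h_x,\ \ \eps^2DV+h_y\big)=0,\qquad V|_{y=0,1}=0,
\end{equation}
where $D=\partial_t+U\partial_x+V\partial_y$. For $\eps=0$ this is the hydrostatic system, which for $\gamma=2$ is Benney's system \cite{Ben}. Its kinetic form and its reduction \eqref{two} go back to Zakharov \cite{Zak}; see also \cite{BB}. Its simple waves were studied in \cite{Tes,GT}. When the collision is fast enough, \eqref{two} resolves the data \eqref{data} by two rarefaction fans. We thicken the streams to obtain smooth hydrostatic flows with $U_y>0$.

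\step{From hydrostatic flows to Euler flows.}
The shear has size $1/\eps$, so the energy estimate only bounds errors by $e^{Ct/\eps}$. For incompressible flows one avoids this by Rayleigh's stability condition \cite{Gre,Br03,MW}. Confined supersonic shear layers, however, have acoustic instabilities \cite{TH}. We therefore do not prescribe the initial data. We choose them by duality, and obtain a right inverse of the linearized operator whose norm is a power of $1/\eps$. A Newton iteration then gives an exact solution.

For incompressible flows such an inverse comes from the coercivity of the second variation of the action, as in Brenier's least action principle \cite{Br89}. This device is used in the recent constructions of singular Euler flows; see \cite{ABC,Zhe} and their references. For a gas the second variation is indefinite, because of sound waves. Our substitute is to test the adjoint equation with the kernel $(t+s)/(t-s)$ along each trajectory. This controls half a time derivative of the displacement. The commutators involve only smooth time averages, and these are compact when the trajectories have no conjugate points.

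\step{The vanishing viscosity limit.}
Reflection leaves a jump of vorticity at the walls, which we remove with an inviscid layer expansion. The resulting flow is smooth, so it persists for small $\nu$.

\section{Shock-free hydrostatic flows}\label{s:hydro}

\subsection{Admissible flows and the kinetic formulation}
The linearization of \eqref{thin} at $W$, applied to $w=(q,w_1,w_2)$, is
\begin{equation}\label{L}
L_Ww=\begin{pmatrix}D(\kappa q)+\rho^{-1}\big((\rho w_1)_x+(\rho w_2)_y\big)\\
Dw_1+w_1U_x+w_2U_y+q_x\\
\eps^2(Dw_2+w_1V_x+w_2V_y)+q_y\end{pmatrix}.
\end{equation}
The third component of an unknown is always required to vanish on the walls $y=0,1$. The components of an equation are numbered $0,1,2$, and $H^\infty=\bigcap_lH^l$.

\begin{definition}\label{adm}
Let $J$ be an open interval. A smooth solution $W^0$ of \eqref{thin} with $\eps=0$ on $J\times\overline\Omega$, with $h>0$, is \emph{admissible} if the following hold on every compact interval $I\subset J$.
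\begin{enumerate}
\item[(A1)] $U_y>0$, and for large $\pm x$ the flow is a steady parallel flow $(h_\pm,U_\pm(y),0)$.
\item[(A2)] Along each trajectory, no nonzero solution of the Jacobi equation $D^2Y+h_{xx}Y=0$ vanishes twice.
\item[(A3)] Let $L^0$ be the operator \eqref{L} at $W^0$ with $\eps=0$. For $r\in H^\infty(I\times\Omega)$ there is $w\in H^\infty(I\times\Omega)$ with $L^0w=r$ and $\|w\|_{H^2}\le C\|r\|_{H^{l_0}}$, where $C$ and $l_0$ do not depend on $r$.
\end{enumerate}
\end{definition}

If $\eps=0$ and $U_y>0$, we can use $v=U(t,x,y)$ as a variable in place of $y$. Let $v^-<v^+$ be its values on the walls and let $f=\rho/U_y$, so that $f\,dv=\rho\,dy$. The momentum equation says that $D=\partial_t+v\partial_x-h_x\partial_v$. The mass equation says that $D$ preserves $f\,dx\,dv$. So \eqref{thin} becomes
\begin{equation}\label{kin}
f_t+vf_x-h_xf_v=0,\qquad v^\pm_t+v^\pm v^\pm_x+h_x=0,\qquad R(h)=\int_{v^-}^{v^+}f\,dv,
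\end{equation}
where $R$ is the inverse of $\rho\mapsto h(\rho)$. Conversely, a smooth positive solution of \eqref{kin} gives a hydrostatic flow through $y=\rho^{-1}\int_{v^-}^vf$, $U=v$ and $V=Dy$.

\subsection{The Riemann problem for two streams}
A simple wave of \eqref{two} is a curve of states, parametrized by a speed $\zeta$, such that
\begin{equation}\label{sw}
dv_i=-\frac{dh}{v_i-\zeta},\qquad dn_i=\frac{n_i\,dh}{(v_i-\zeta)^2},\qquad S_0=R(h),\quad S_2=R'(h),\qquad S_j:=\sum_i\frac{n_i}{(v_i-\zeta)^j}.
\end{equation}
Composed with any solution of $\zeta_t+\zeta\zeta_x=0$, it solves \eqref{two}. From \eqref{sw} we get
\begin{equation}\label{dS}
dS_j=(j+1)S_{j+2}\,dh+jS_{j+1}\,d\zeta .
\end{equation}
In this section a dot denotes $d/d\zeta$. Differentiating $S_2=R'(h)$ twice gives
\begin{equation}\label{hdot}
\Gamma\dot h=-2S_3,\qquad\Gamma\ddot h=-6S_4-20S_5\dot h-(15S_6-R''')\dot h^2,\qquad\Gamma:=3S_4-R''.
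\end{equation}
Since $R$ is a power, $R''=(2-\gamma)S_2^2/S_0$ and $R'''=(2-\gamma)(3-2\gamma)S_2^3/S_0^2$. In particular $\Gamma\ge2S_4>0$, by the Cauchy--Schwarz inequality.

\begin{lemma}\label{fans}
There is $M_\gamma$, with $M_2=2$, such that under \eqref{strong} there exist a middle state $(n_i^*,v_i^*)$, a number $z\in(v_2^*,v_1^*)$, and two simple waves issuing from the middle state, as follows. The right wave is smooth on an interval $[\zeta^*,\zeta^\sharp]$ and ends at $n_1=0$, $(n_2,v_2)=(\rho_+,u_+)$. On $[\zeta^*,\zeta^\sharp)$ it has $n_i>0$, $v_2<z<\zeta<v_1$ and $S_3>0$. Moreover
\begin{equation}\label{fanprop}
\dot h(\zeta^\sharp)=0,\qquad\max\ddot h<\frac14,\qquad\sum_i\frac{n_i}{(v_i-z)^2}<R'(h).
\end{equation}
The left wave has the mirror properties and ends at $n_2=0$, $(n_1,v_1)=(\rho_-,u_-)$.
\end{lemma}

\begin{proof}
We prove this for large $M_\gamma$; the value $M_2=2$ is obtained in Appendix~\ref{a:sw}. Start from a state with $v_1^*-v_2^*\ge Mc^*$, where $c^*=c(n_1^*+n_2^*)$ and $M$ is large. For every state with $v_1-v_2\ge Mc$, the equation $S_2=R'=\rho/c^2$ has a root $\zeta=v_1-a$ with
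\[
a=c\sqrt{n_1/\rho}\,\big(1+O(M^{-2})\big).
\]
By the implicit function theorem, $a/\sqrt{n_1}$ is a smooth positive function of $(\sqrt{n_1},n_2,v_1,v_2)$ up to $n_1=0$. We use $\sqrt{n_1}$ as the parameter in \eqref{sw}. Then $dh=2a^2\,d\sqrt{n_1}/\sqrt{n_1}$, and the system is regular up to $n_1=0$.

As $n_1$ decreases, $h$ and $v_2$ decrease and $v_1$ increases. So $v_1-v_2\ge Mc$ persists. The total change of $h$ is at most $(c^*)^2/(\gamma-1)$. Hence $v_2$ changes by $O(c^*/M)$ and $\log n_2$ by $O(M^{-2})$, and the wave reaches $n_1=0$. The left wave is symmetric.

Consider the continuous map that sends $(\log n_1^*,v_1^*,\log n_2^*,v_2^*)$ to the corresponding data of the two end states. Restrict it to the box centered at $(\log\rho_-,u_-,\log\rho_+,u_+)$, with radius $1$ in the logarithms and $c_-+c_+$ in the velocities. If $M_\gamma$ is large, it moves each coordinate by less than its radius. By Brouwer's theorem it attains the center.

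Put $\vartheta=(2-\gamma)n_1/\rho\in[0,1]$. Along the right wave, $S_j=n_1a^{-j}(1+O(M^{-2}))$ for $2\le j\le6$. Hence
\[
R''=n_1a^{-4}\big(\vartheta+O(M^{-2})\big),\qquad R'''\le n_1a^{-6}\big(\vartheta^2+O(M^{-2})\big).
\]
Now \eqref{hdot} gives
\[
\dot h=-\frac{2a}{3-\vartheta}\big(1+O(M^{-2})\big),\qquad\ddot h\le\frac{2(1-\vartheta)(3+\vartheta)}{(3-\vartheta)^3}+O(M^{-2}).
\]
The first formula shows that $d\zeta/d\sqrt{n_1}<0$ up to $n_1=0$. So the wave is smooth in $\zeta$, and $\dot h(\zeta^\sharp)=0$. The second gives $\max\ddot h<1/4$ for large $M$, because
\[
(3-\vartheta)^3-8(1-\vartheta)(3+\vartheta)\ge3-11\vartheta+16\vartheta^2>1 .
\]
Finally, for $z=(v_1^*+v_2^*)/2$ the sum in \eqref{fanprop} is at most $4\rho/(Mc)^2<R'$.
\end{proof}

Setting $\zeta=x_1/t$ in the two waves, and extending by constants, gives the self-similar solution in Theorem~\ref{thm1}. Its density decreases strictly from the middle state to each end state.

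\subsection{Approximation by admissible flows}
\begin{proposition}\label{hydro}
Assume \eqref{strong}. There are admissible flows on $J=(0,k+2)$, with $\rho$, $1/\rho$ and $U$ bounded independently of $k$, such that as $k\to\infty$:
\begin{enumerate}
\item[(a)] $\int_0^1\rho F(U)\,dy\to\sum_in_iF(v_i)(x/t)$ for continuous $F$, uniformly in $x$ and locally uniformly in $t>0$;
\item[(b)] $(\rho,U)|_{t=1/k}\to(\hat\rho,\hat u_1)$ in $L^2_{\rm ul}(\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We describe the right wave; the left one is treated symmetrically.

\step{Step 1: Smoothing the fan.}
Let $\beta,\delta>0$ be small. Choose a smooth nonincreasing function $g$ with $g=1$ for $x\le0$ and $g=\delta$ for $x\ge1/k$. We can arrange that $g''\le0$ where $g\ge3\delta$, and that $g''\le Ck^2/\delta$ everywhere. The function $e=(\zeta^\sharp-\zeta^*)g^{1+\beta}$ satisfies
\[
ee''\le\beta(e')^2+Ck^2\delta^{2\beta}.
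\]
Solve $\zeta_t+\zeta\zeta_x=0$ with the nondecreasing data $\zeta_0=\zeta^\sharp-e$. By \eqref{fanprop}, $0\le-\dot h\le C(\zeta^\sharp-\zeta)$. Along characteristics we therefore have
\begin{equation}\label{hxx}
t^2h_{xx}=\frac{\ddot h\,(t\zeta_0')^2}{(1+t\zeta_0')^2}+\frac{t^2\dot h\,\zeta_0''}{(1+t\zeta_0')^3}\le(\max\ddot h)_+ +C\beta+Ct^2k^2\delta^{2\beta}.
\end{equation}
Fix $\beta$, and then $\delta\le1/k$, so that the right side is less than $1/4$ for $t\le k+2$. Note that $\zeta$ stays in a compact subset of $[\zeta^*,\zeta^\sharp)$.

\step{Step 2: Thickening the streams.}
For small $\theta>0$ choose a smooth function $f^*>0$ on $[v_2^*,v_1^*]$, equal to $\theta$ on $[v_2^*+\theta,v_1^*-\theta]$ and constant near each endpoint. We require it to be nonincreasing with mass $n_2^*$ on the left end interval, and nondecreasing with mass $n_1^*$ on the right one. Define a signed measure by $\int F\,d\sm=\int F'f^*\,da$. It is supported in the two end intervals. If $\mathcal K$ is a fixed small closed neighborhood of $\{v_1^*,v_2^*\}$, then
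\begin{equation}\label{mconv}
\Big|\int F\,d\sm-\sum_in_i^*F'(v_i^*)\Big|\le C\theta\|F\|_{C^2(\mathcal K)} .
\end{equation}
For $j\ge2$ we now put $S_j=(1-j)^{-1}\int(\sv-\zeta)^{1-j}d\sm$. We solve the following ODE for $(\sv,h)\in C^2(\mathcal K)\times\R$:
\begin{equation}\label{ode}
\dot\sv=-\frac{\dot h}{\sv-\zeta},\qquad\dot h=-\frac{2S_3}{3S_4-R''(h)} .
\end{equation}
We start from $\sv(a)=a$ and $R(h)=\int f^*$, at the root $\zeta^*_\theta$ of $S_2=R'(h)$ near $\zeta^*$. This root exists for small $\theta$ because $\partial_\zeta S_2=2S_3\ne0$.

If $\sm$ is replaced by its limit in \eqref{mconv}, then \eqref{ode} is solved by the wave of Lemma~\ref{fans}, with $v_i=\sv(v_i^*)$ and $n_i=n_i^*\partial_a\sv(v_i^*)$. On the range of $\zeta$ used in Step~1 we have $\sv\ne\zeta$ if $\mathcal K$ is small. By continuous dependence, \eqref{ode} is solvable for small $\theta$ on the same range shifted by $\zeta_\theta^*-\zeta^*$. As $\theta\to0$ the solution converges, together with its $\zeta$-derivatives. The function $\sv$ is smooth and increasing in $a$, since it is the flow of a scalar ODE.

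Formula \eqref{dS} still holds for $j\ge2$, so \eqref{ode} preserves the relation $S_2=R'(h)$. Since $d\int\sv\,d\sm=S_2\,dh$, it also preserves $\int\sv\,d\sm=R(h)$. Compose with the solution of Burgers' equation with data $\zeta_0+\zeta_\theta^*-\zeta^*$. Then $\sv_t+\sv\sv_x+h_x=0$ for each $a$. Define $v^-=\sv(v_2^*)$ and $v^+=\sv(v_1^*)$. Put $f(t,x,\sv(t,x,a))=f^*(a)$ for $a$ in the end intervals, and $f=\theta$ in between. This is a smooth positive solution of \eqref{kin}.

The left wave starts in $x\le0$ with speeds below $z$, and the right wave in $x\ge0$ with speeds above $z$. So they remain separated by the middle state. Thus (A1) holds. For small $\theta$ we still have $h_{xx}\le1/(4t^2)$ on $J$, and Sturm comparison with $Y=\sqrt t$ gives (A2). The uniform bounds and (a) hold if $\theta=\theta(k)$ is small enough. At $t=1/k$ the flow equals its end states for $|x|\ge C/k$. There $f\,dv$ tends to $\rho_\pm\delta_{u_\pm}$, which gives (b).

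\step{Step 3: The linearized problem.}
It remains to check (A3). Subtracting $\int_0^yr_2$ from $q$, we may assume $r_2=0$, so that $q=q(t,x)$. The mass equation and the wall conditions then determine $q_t$ and $w_2$. This leaves an evolution equation for $(q,w_1)$. By Duhamel's formula it suffices to solve its homogeneous Cauchy problem with a finite loss of derivatives.

The change of unknowns $(h,U)\mapsto(f,v^\pm)$ conjugates the hydrostatic evolution to \eqref{kin}. Its differential and the inverse of its differential lose finitely many derivatives. So we may linearize \eqref{kin} instead:
\[
D\varphi=q_xf_v,\qquad\psi^\pm_t+(v^\pm\psi^\pm+q)_x=0,\qquad R'q=\int\varphi\,dv+f(v^+)\psi^+-f(v^-)\psi^- .
\]
Let $\varphi_0$ solve $D\varphi_0=0$ with the given data. We look for $\varphi=\varphi_0-f_v\psi$, where $\psi(t,x,a)$ equals $\psi^\pm$ at the endpoints and vanishes initially for all other $a$. Since $f_v=(f^*)'(a)/\partial_a\sv$, the system holds if
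\begin{equation}\label{psi}
\psi_t+(\mathcal A\psi)_x=-\Big(\frac1{R'}\int\varphi_0\,dv\Big)_x,\qquad\mathcal A\psi:=\sv\psi+\frac1{R'}\int\psi\,d\sm .
\end{equation}

We claim that \eqref{psi} is symmetrizable in the Hilbert space $L^2(|\sm|)$. The operator $\mathcal A$ is symmetric for the indefinite form $\int\psi\tilde\psi\,d\sm$. The support of $\sm$ splits into four separated pieces: an atom, two smooth parts, and an atom. Their signs are $-,+,-,+$. Let $z_\mp(t,x)$ be the values of $\sv$ at fixed points of the first and third gaps. The number $z$ lies in the image of the second gap. So $\Theta(\sv)$ has the sign of $\sm$ and is bounded away from zero, where $\Theta(v)=(v-z_-)(v-z_+)/(v-z)$. Inverting the rank-one perturbation $\mathcal A-z$, we find
\[
\int\psi\,\Theta(\mathcal A)\psi\,d\sm=\int\Theta(\sv)\psi^2d\sm+\frac1{R'}\Big(\int\psi\,d\sm\Big)^2+\frac{(z-z_-)(z_+-z)}{R'+\int(\sv-z)^{-1}d\sm}\Big(\int\frac{\psi\,d\sm}{\sv-z}\Big)^2 .
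\]
The last denominator is positive for small $\theta$, by \eqref{fanprop} and \eqref{mconv}. So this is an equivalent scalar product, smooth in $(t,x)$, for which $\mathcal A$ is symmetric. The energy method now solves \eqref{psi} in $H^l(\R;L^2(|\sm|))$ for every $l$. This gives $q\in H^\infty$ with bounds. The regularity of $\varphi$ then follows from its transport equation.
\end{proof}

\section{Exact Euler flows in a thin channel}\label{s:thin}

\begin{theorem}\label{shadow}
Let $W^0$ be admissible on $J$, let $I\subset J$ be a compact interval, and let $l\ge3$. For all small $\eps$, system \eqref{thin} has a solution $W^\eps$ on $I\times\Omega$ with $\|W^\eps-W^0\|_{H^l(I\times\Omega)}\le C\eps^2$.
\end{theorem}

\subsection{The approximate solution and the adjoint system}
After translating time and rescaling $(t,x,V,\eps)$, we may assume that $I=[0,T]$ and $[-7,T+4]\subset J$. We work on $-6\le t\le T+4$.

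In a formal series $W^0+\sum_{j\ge1}\eps^{2j}W^j$, each $W^j$ solves an equation $L^0W^j=r^j$ whose source depends on the earlier terms. By (A1) and induction $r^j\in H^\infty$, so (A3) applies. Borel summation gives $W^a$ such that, in every Sobolev norm,
\begin{equation}\label{Wa}
W^a-W^0=O(\eps^2),\qquad\cE(W^a)=O(\eps^\infty).
\end{equation}

For $\Psi=(\phi,\xi,\eta)$ put $\Xi=\xi\partial_x+\eta\partial_y$, $\dv_\rho\Xi=\rho^{-1}((\rho\xi)_x+(\rho\eta)_y)$, and
\begin{equation}\label{T}
\cT_W\Psi=\begin{pmatrix}\kappa D\phi+\dv_\rho\Xi\\
D\xi-U_x\xi-\eps^2V_x\eta+\phi_x\\
\eps^2(D\eta-V_y\eta)-U_y\xi+\phi_y\end{pmatrix}.
\end{equation}
The adjoint of $L_W$ for the measure $\rho\,dx\,dy\,dt$ is
\[
L_W^*=-\cT_W-\cE_0(W)\operatorname{diag}(\kappa,1,\eps^2),
\]
with $\eta=0$ on the walls. Let $\cT_W\Psi=G$ and $P=D\phi$. We apply $D$ to the last two equations and use
\begin{equation}\label{comm}
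[\partial_x,D]=U_x\partial_x+V_x\partial_y,\qquad[\partial_y,D]=U_y\partial_x+V_y\partial_y .
\end{equation}
For any $W$ this gives
\begin{equation}\label{second}
\begin{aligned}
D^2\xi+P_x&=(DU)_x\xi+\eps^2(DV)_x\eta+DG_1+U_xG_1+V_xG_2=:g_1,\\
\eps^2D^2\eta+P_y&=(DU)_y\xi+\eps^2(DV)_y\eta+DG_2+U_yG_1+V_yG_2=:g_2 .
\end{aligned}
\end{equation}

\begin{notation}
We write $\|\cdot\|_s$ for space-time Sobolev norms. For $s<0$ they are the norms dual to $H_0^{-s}$. We label the trajectories of $D$ by their positions $\alpha\in\Omega$ at $t=-6$. In the variables $(t,\alpha)$ we have $D=\partial_t$, and we put
\[
|f|_s=\|f\|_{L^2(\Omega_\alpha;H^s(\R_t))}.
\]
For $W=W^a$, this change of variables and its inverse have derivatives bounded uniformly in $\eps$. Constants $C$ never depend on $\eps$.
\end{notation}

\subsection{The main estimate}
Let $\tilde\rho$ solve the continuity equation exactly for the velocity of $W^a$, with $\tilde\rho=\rho^a$ at $t=-6$. Then $\tilde\rho-\rho^a=O(\eps^\infty)$. Let $\widetilde\cT$ be $\cT_{W^a}$ with $\dv_{\tilde\rho}$ in place of $\dv_\rho$.

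\begin{proposition}\label{main}
If $\eps$ is small, then every $\Psi\in H^\infty$ supported in $-5\le t\le T+3$, with $\eta=0$ on the walls, satisfies
\[
\|\Psi\|_{-1}\le\eps^{-4}\|\widetilde\cT\Psi\|_2 .
\]
\end{proposition}

\begin{proof}
In this proof we write $\rho$ for $\tilde\rho$, and $\nabla$ is the spatial gradient. In the labels, the measure $d\varrho=\rho\,dx\,dy$ does not depend on $t$. Let $G=\widetilde\cT\Psi$ and $\mathcal N=|\xi|_{1/2}+\eps|\eta|_{1/2}$. Equations \eqref{second} hold, and $(DU)_y=O(\eps^2)$ by \eqref{Wa}.

\step{Step 1: Bounds on the pressure.}
By \eqref{second}, $|\nabla P|_{-2}\le C(\mathcal N+\|G\|_1)$. Let $\chi_j(x)=\chi(x-j)$ for $j\in\mathbb Z$, where $\chi\ge0$ is a bump function. Let $B_j$ be a rectangle of labels, of fixed size, containing all particles that visit the support of $\chi_j$. Testing $\kappa P+\dv_\rho\Xi=G_0$ with $\chi_j$ gives
\[
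\int\kappa P\chi_j\,d\varrho=\int(\xi\chi_j'+G_0\chi_j)\,d\varrho .
\]
By Poincar\'e's inequality we can replace $P$ on the left by its mean over $B_j$. The error in $H^{-2}_t$ is bounded by the norm of $\nabla P$ in $L^2(B_j;H^{-2}_t)$. This bounds the mean in $H_t^{-2}$. Summing squares over $j$, and using the compact support in time, we get
\begin{equation}\label{Pbd}
|\phi|_{-1}+|P|_{-2}+|\nabla P|_{-2}\le C(\mathcal N+\|G\|_1).
\end{equation}
It therefore suffices to prove that $\mathcal N\le\eps^{-2}\|G\|_2$. If this fails, there is a sequence with
\[
\eps\to0,\qquad\mathcal N=1,\qquad\|G\|_2\le\eps^2 .
\]
All limits below are taken along it. By \eqref{second},
\begin{equation}\label{Py}
|g_2|_0+|P_y|_{-2}\le C\eps(\eps|\eta|_0+\eps).
\end{equation}

\step{Step 2: Weak convergence.}
Given $r\in H^\infty$, take $w$ from (A3). The adjoint of $-\widetilde\cT$ differs from $L^0$ by a first-order operator with coefficients $O(\eps^2)$. Hence
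\[
\Big|\iint r\cdot\Psi\,d\varrho\,dt\Big|\le C\|w\|_2\big(\|G\|_0+\eps^2|\Psi|_{-1}\big)\le C\eps\|r\|_{l_0}.
\]
So $\Psi$, extended by zero, tends to zero in $H^{-l_0}(\R^3)$. For a function $a(t,\alpha)$ that is bounded with all its derivatives, put $M_a=\int aP\,dt$. By \eqref{Pbd} and interpolation,
\begin{equation}\label{Ma}
\|M_a\|_{H^1(\Omega)}\le C\|a\|_{C^3},\qquad M_a\to0\ \text{in }L^2(\Omega).
\end{equation}

\step{Step 3: Strong convergence of $M_a$ and $\xi$.}
This is where (A2) enters. Let $X(t,\alpha)$ be the $x$-coordinate of a particle. For the flow $W^0$, the derivative $eX$ in any label direction $e$ solves the Jacobi equation. The Wronskian of $\partial_{\alpha_1}X$ and $\partial_{\alpha_2}X$ is $U_y|_{t=-6}>0$, so every solution arises in this way. By (A2), a solution that vanishes at $t=-7$ has a fixed sign on $[-6,T+4]$.

The directions $e$ with $eX>0$ on this interval therefore form a nonempty open convex cone. It contains $\partial_{\alpha_1}$ near the walls and for large $|\alpha_1|$. A partition of unity gives a smooth field $e_1(\alpha)$ with $e_1X\ge C^{-1}$, equal to $\partial_{\alpha_1}$ in those regions. Put $e_2=\partial_{\alpha_2}$. For $W^0$, and hence for $W^a$,
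\begin{equation}\label{frame}
\tau:=\frac{e_2X}{e_1X}\ \text{ satisfies }\ \partial_t\tau\ge C^{-1},\qquad\partial_y=\mathsf j\,(e_2-\tau e_1),\quad C^{-1}\le\mathsf j\le C .
\end{equation}
The first claim follows from the Wronskian. The second holds because both sides annihilate $X$. Let $\tau_0$ be the function $\tau$ for $W^0$.

We claim that $M_a\to0$ in $H^1(\Omega)$ for every $a$. This is true for $a=1$, since $M_1=\int D\phi\,dt=0$. Suppose that it is true for $a$, and put $m_j=M_{\tau_0^ja}$. By \eqref{Py}--\eqref{frame},
\[
e_2m_j-e_1m_{j+1}\to0\quad\text{in }L^2(\Omega).
\]
For $j=0$ this gives $e_1m_1\to0$. For $j=1$ it gives
\[
\|e_2m_1\|_{L^2}^2=\int_\Omega(e_2m_1\,e_1m_2-e_1m_1\,e_2m_2)\,d\alpha+o(1).
\]
The integrand is a smooth multiple of a Jacobian, and we integrate by parts. The interior terms are $O(\|m_2\|_{L^2}\|m_1\|_{H^1})=o(1)$. The wall terms are $\pm\int m_2\,\partial_{\alpha_1}m_1\,d\alpha_1$. They tend to zero because $m_2$ is bounded in $H^{1/2}(\partial\Omega)$ and, by the Fourier transform in $\alpha_1$,
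\[
\|m_1\|^2_{H^{1/2}(\partial\Omega)}\le C\|m_1\|_{H^1}\big(\|e_1m_1\|_{L^2}+\|m_1\|_{L^2}\big)\to0 .
\]
So the claim holds for $\tau_0a$. Hence it holds for all polynomials in $\tau_0$ whose coefficients are smooth functions of $\alpha$ with bounded derivatives. Since $\partial_t\tau_0\ge C^{-1}$, these approximate every $a$ in $C^3$, for instance by Bernstein polynomials. The claim follows from \eqref{Ma}.

Expanding in a Fourier series in time and using \eqref{Pbd}, we get $|P|_{-3}+|\nabla P|_{-3}\to0$. The first equation of \eqref{second} is an ODE for $\xi$ with zero initial data, so $|\xi|_{-1}\to0$. Interpolating with $\mathcal N=1$, we obtain
\begin{equation}\label{strongP}
|P|_{-3}+|\nabla P|_{-3}+|\xi|_0\to0 .
\end{equation}

\step{Step 4: Strong convergence of $\eps\eta$.}
We use a div-curl argument \cite{Mur}. Fix $a(t,\alpha)$ as above. For $\beta\in\R$ define on the label space
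\[
N_\beta=\int ae^{i\beta\tau_0}\,\eps\eta\,\mathsf j\,dt,\qquad Z=\int ae^{i\beta\tau_0}\,\eps\,\Xi\,dt=N_\beta\,e_2+i\partial_\beta N_\beta\,e_1+o_{L^2}(1).
\]
The field $Z$ is tangent to the walls, and we extend it by zero. Both $Z$ and $\dv Z$ are bounded in $L^2(\R^2)$, since $\dv_\rho\Xi=G_0-\kappa P$. Both tend to zero in a negative Sobolev space, by Step~2. Write
\[
Z=\nabla^\perp\psi+(1-\Delta)^{-1}(Z-\nabla\dv Z),\qquad\psi=-(1-\Delta)^{-1}\operatorname{curl}Z .
\]
By interpolation, $\psi$ and the second summand tend to zero in $L^2$. One integration by parts gives $\int\det(Z,\bar Z)/\det(e_1,e_2)\,d\alpha\to0$. This says that $\partial_\beta\|N_\beta\|^2_{L^2}\to0$ for each $\beta$. The derivative is uniformly bounded, so $\|N_0\|_{L^2}^2-\|N_\beta\|_{L^2}^2\to0$.

On the other hand $\|N_\beta\|_{L^2}\le C|\beta|^{-1/2}\eps|\eta|_{1/2}$, because $\partial_t\tau_0\ge C^{-1}$. Taking $\beta$ large, we find $N_0\to0$. Since $a$ is arbitrary and $\eps|\eta|_{1/2}\le1$, this and \eqref{Py} give
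\begin{equation}\label{strongeta}
\eps|\eta|_0\to0,\qquad|g_2|_0+|P_y|_{-2}=o(\eps).
\end{equation}

\step{Step 5: The mixed terms.}
The function $\eta$ itself need not be bounded. We claim nevertheless that for every kernel $k(t,s,\alpha)$ that is bounded with all its derivatives,
\begin{equation}\label{mixed}
\iiint k\,\eta(s)\,e_iP(t)\,dt\,ds\,d\varrho\to0,\qquad i=1,2 .
\end{equation}
Let $\partial_x^t,\partial_y^t$ denote $\partial_x,\partial_y$ at time $t$, viewed as vector fields on the label space. By \eqref{strongeta}, the claim holds with $\partial_y^tP(t)$ in place of $e_iP(t)$. So by \eqref{frame} it suffices to treat $i=1$.

We can write $k(t,s)=k(s,s)+(\tau(t)-\tau(s))k_1(t,s)$ with $k_1$ smooth. The first term contributes nothing, because $\int P\,dt=0$. For the second we use
\[
(\tau(t)-\tau(s))\,e_1=\mathsf j(s)^{-1}\partial_y^s-\mathsf j(t)^{-1}\partial_y^t .
\]
We are left with $\iiint k_2\,\eta(s)\,\partial^s_yP(t)$ for a smooth kernel $k_2$. Put
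\[
m(s)=\int k_2P\,dt,\qquad\tilde m(s)=\int(\partial_y^sk_2)P\,dt,\qquad\varphi=m-\cI\tilde m,
\]
where $\cI=\int_0^y\,dy'$ at fixed time and fixed $x$. By \eqref{strongP}, the functions $m,\tilde m$ and all their $D$-derivatives tend to zero in $L^2_tH^1$. So does $\varphi$ itself. The remaining term equals
\[
\iint\eta\,\varphi_y\,d\varrho\,ds=\iint\big(-\xi\varphi_x-G_0\varphi+\kappa P\varphi\big)\,d\varrho\,ds .
\]
The first two terms tend to zero. For the third, \eqref{Pbd} allows us to write $P=\sum_{j\le2}D^jP_j$, with $P_j$ bounded in $L^2_tH^1$ and compactly supported in time. A direct computation gives
\[
D\cI\tilde m=\cI(D\tilde m+V_y\tilde m)+U\,\cI\tilde m_x-\cI(U\tilde m_x).
\]
Applying this twice, we see that $D^j(\kappa\varphi)=\varphi_j+\partial_x\tilde\varphi_j$ for $j\le2$, where $\varphi_j,\tilde\varphi_j\to0$ in $L^2$. Integrating by parts in $D$ and in $x$ proves \eqref{mixed}.

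\step{Step 6: The Hilbert transform along trajectories.}
Let
\[
\cM f(t)=\mathrm{p.v.}\!\int k_0(t,s)f(s)\,ds,\qquad k_0(t,s)=\frac{t+s}{t-s}.
\]
Thus $\cM=\pi(t\mathcal H+\mathcal Ht)$, where $\mathcal H$ is the Hilbert transform. It is antisymmetric, and it is bounded on Sobolev spaces locally in time. Since $[\partial_t^2,\cM]=4\pi|\partial_t|$, every real compactly supported $f$ satisfies
\[
\int\partial_t^2f\,\cM f\,dt=2\pi\big\||\partial_t|^{1/2}f\big\|_{L^2}^2 .
\]
Multiply the equations \eqref{second} by $\cM\xi$ and $\cM\eta$, and integrate. We obtain
\begin{equation}\label{final}
C^{-1}\mathcal N^2\le\iint(g_1\cM\xi+g_2\cM\eta)\,dt\,d\varrho-\iiint k_0\big(\xi(s)\partial_x^t+\eta(s)\partial_y^t\big)P(t)\,dt\,ds\,d\varrho .
\end{equation}
The first integral tends to zero by \eqref{strongP} and \eqref{strongeta}. In the second, we replace $\partial^t_x,\partial^t_y$ by $\partial^s_x,\partial^s_y$. The differences vanish at $t=s$, so the errors have smooth kernels. They tend to zero by \eqref{strongP} and \eqref{mixed}. Integrating by parts in the labels, what remains is
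\[
\iiint k_0\,\Xi(s)P(t)=\iiint k_0\,P(t)\,(\kappa P-G_0)(s)
=\frac12\iiint k_0\,\big(\kappa(s)-\kappa(t)\big)P(t)P(s)+O(|P|_{-2}\|G\|_2).
\]
The last kernel is smooth, so this tends to zero by \eqref{strongP}. Hence \eqref{final} contradicts $\mathcal N=1$.
\end{proof}

\subsection{A right inverse with polynomial bounds}
We next need to know that exponential growth cannot occur at high frequencies alone. Let $W=W^a+b$, where $b\in H^\infty$ and $\|b\|_d\le\eps^N$. Here $d$ is a large absolute constant and $N\ge2$. We write $L=L_W$ and $Q_s=(-6,s)\times\Omega$. The letter $K$ denotes a power of $1/\eps$ whose exponent may depend on the Sobolev indices, but not on $N$.

\begin{lemma}\label{HF}
Let $m\ge3$ and $n\ge1$, and let $\eps$ be small.
\begin{enumerate}
\item[(a)] If $w\in H^\infty$ vanishes for $t\le-5$, and $0\le s\le T+2$, then
\[
\|w\|_{H^{m-1}(Q_s)}\le K\big(\|Lw\|_{H^m(Q_{s+1})}+\|b\|_{m+1}\|w\|_{L^\infty(Q_{s+1})}+\|w\|_{H^{-n}(Q_{s+1})}\big).
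\]
For $m=3$ the middle term can be omitted.
\item[(b)] If $N$ is large and $\Psi\in H^\infty$ vanishes for $t\ge T+3$, then
\[
\|\Psi\|_{H^4(t>-4)}\le K\big(\|L^*\Psi\|_5+\|\Psi\|_{H^{-n}(t>-5)}\big).
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{a:HF}. We also use the following classical fact \cite{Rau,Sec}. Consider a symmetric hyperbolic system with smooth coefficients whose derivatives are bounded. Assume that the boundary matrix has constant rank on the boundary and that the boundary condition is maximal dissipative. Then each $H^\infty$ source that vanishes in the past has a unique $H^\infty$ solution that vanishes in the past, and each Sobolev norm of the solution involves only finitely many derivatives of the source and coefficients. For fixed $\eps$ this applies to $L$, and backward in time to $L^*$.

\begin{proposition}\label{inverse}
For each $m\ge d$ there is $N$ such that the following holds for small $\eps$. If $b,r\in H^\infty(I\times\Omega)$ and $\|b\|_d\le\eps^{N+1}$, then $L_{W^a+b}\,w=r$ has a solution $w\in H^\infty(I\times\Omega)$ with
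\begin{equation}\label{tame}
\|w\|_j\le\eps^{-N}\big(\|r\|_{j+1}+\|b\|_{j+2}\|r\|_3\big),\qquad2\le j\le m .
\end{equation}
\end{proposition}

\begin{proof}
Extend $b$ and $r$ in time, boundedly in all Sobolev norms, so that they are supported in $-1<t<T+1$. We will add an auxiliary source in the region $\mathcal O=(-5,-1)\times\Omega$. On $I$ its only effect is to choose the initial data.

Let $n=m+1$. For $G\in C_c^\infty(Q_{T+3})$, let $\Psi_G$ solve $L^*\Psi=G$ and vanish for $t\ge T+3$. Take a smooth $\chi(t)$ equal to $0$ for $t\le-3$ and to $1$ for $t\ge-2$. The coefficients of $L^*+\widetilde\cT$ are $O(\eps^N)$ in $C^2$. So Proposition~\ref{main} gives
\[
\|\chi\Psi_G\|_{-1}\le K\big(\|G\|_2+\|\Psi_G\|_{H^2(-3<t<-2)}+\eps^N\|\Psi_G\|_{H^3(t>-3)}\big).
\]
We insert this in Lemma~\ref{HF}(b), and interpolate the middle term between $H^4$ and $H^{-n}$. For large $N$ we get
\begin{equation}\label{obs}
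\|\Psi_G\|_{H^4(t>-4)}\le K\big(\|G\|_5+\|\Psi_G\|_{H^{-n}(\mathcal O)}\big).
\end{equation}
Hence the functional $(G,\Psi_G|_{\mathcal O})\mapsto\int\rho\,r\cdot\Psi_G$ has norm at most $K\|r\|_0$ on a subspace of $H^5_0\times H^{-n}(\mathcal O)$. Recall that $b=0$ on $\mathcal O$. By the Hahn--Banach theorem there is $f\in H_0^n(\mathcal O)$ with
\[
\|f\|_n\le K\|r\|_0,\qquad\Big|\int\rho\,(r+f)\cdot\Psi_G\Big|\le K\|r\|_0\|G\|_5\quad\text{for all }G .
\]
For fixed $\eps$ the map $G\mapsto\Psi_G$ is bounded in $L^2$. So by density we may take $f\in C_c^\infty(\mathcal O)$.

Let $w$ be the forward solution of $Lw=r+f$. The last integral equals $\int\rho\,w\cdot G$. Therefore $\|w\|_{H^{-5}(Q_{T+3})}\le K\|r\|_0$. Lemma~\ref{HF}(a) with index $3$ gives $\|w\|_{H^2(Q_{T+2})}\le K\|r\|_3$, which also bounds $w$ in $L^\infty$. Applying it again with index $j+1$, and enlarging $N$, gives \eqref{tame}.
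\end{proof}

\subsection{Proof of Theorem~\ref{shadow}}
We use Moser's iteration \cite{Mos}. Assume $l\ge d$, fix $m=2l+140$, and take $N$ from Proposition~\ref{inverse}. Let $\mathcal S_\theta$ be a standard smoothing operator on $I\times\Omega$, followed by the correction, affine in $y$, that restores the wall condition. This correction costs at most one derivative. So, for $w$ satisfying the wall condition,
\[
\|\mathcal S_\theta w\|_{j+i}\le C\theta^{i+1}\|w\|_j,\qquad\|w-\mathcal S_\theta w\|_1\le C\theta^{2-m}\|w\|_m .
\]
Put $\theta_0=\eps^{-N-2}$, $\theta_{n+1}=\theta_n^{3/2}$ and $b_0=0$. Given $b_n$, let $r_n=\cE(W^a+b_n)$. Solve $L_{W^a+b_n}w^n=-r_n$ by Proposition~\ref{inverse}, and set $b_{n+1}=b_n+\mathcal S_{\theta_n}w^n$. We prove by induction that
\begin{equation}\label{ind}
\|b_n\|_l\le\sum_{i<n}\theta_i^{-1}\le\eps^{N+1},\qquad1+\|b_n\|_{m+2}\le\theta_n^{12},\qquad\|r_n\|_0\le\theta_n^{-m/2}.
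\end{equation}
For $n=0$ this follows from \eqref{Wa}. Assume it for $n$, and write $\theta=\theta_n$. Then $\|r_n\|_{m+1}\le C\theta^{12}$, and interpolation gives $\|r_n\|_3\le\theta^{3-m/2}$. By \eqref{tame},
\[
\|w^n\|_m\le\theta^{13},\qquad\|w^n\|_2\le\theta^{16-m/2}.
\]
Hence $\|\mathcal S_\theta w^n\|_l\le\theta^{-1}$ and $\|\mathcal S_\theta w^n\|_{m+2}\le\theta^{17}$. Taylor's formula gives
\[
\|r_{n+1}\|_0\le C\|\mathcal S_\theta w^n\|_2^2+C\|w^n-\mathcal S_\theta w^n\|_1\le C\theta^{34-m}\le\theta^{-3m/4}.
\]
This proves \eqref{ind} for $n+1$. So $b_n$ converges in $H^l$, and $W^\eps=W^a+\lim b_n$ solves \eqref{thin}. \qed

\section{Vanishing viscosity limit}\label{s:limit}

Fix $k$ and the corresponding flow from Proposition~\ref{hydro}. Apply Theorem~\ref{shadow} on $I=[1/(2k),k+1]$, with $l$ a large absolute constant. Choose $\eps\le1/k$ with $1/(2\eps)\in\mathbb N$, so small that $|W^\eps-W^0|+\eps|V^\eps|\le1/k$.

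We return to the physical variables and now write $W=(h,u_1,u_2)$. Extend $W$ to $\R\times\T$ by reflection across the walls, with $h,u_1$ even and $u_2$ odd. The result is a Lipschitz solution of \eqref{Euler}. From now on, constants may depend on $k$ and $\eps$. Let $I'=[1/k,k+1]$.

\begin{lemma}\label{layer}
For small $\delta>0$ there is $W_\delta$ on $I'\times\R\times\T$ with
\[
|W_\delta-W|\le C\delta,\qquad|\nabla^{1+j}W_\delta|\le C\delta^{-j}\quad(0\le j\le5),
\]
which solves \eqref{Euler} up to an error $O(\delta^5)$ in $L^\infty(I';H^3)$. On each half $\pm x_1>0$ it differs from a steady parallel flow by a function in $H^8$.
\end{lemma}
The proof is in Appendix~\ref{a:layer}.

\subsection{Proofs of Theorems~\ref{thm1} and \ref{thm2}}
We first cut off the jets. Let $0\le\chi\le1$ be a bump function equal to $1$ near $0$, and let $\hat W$ be the state \eqref{data}. Put
\[
\widetilde W=\chi(x_1/\ell)\,W_\delta+(1-\chi(x_1/\ell))\,\hat W .
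\]
A convex combination of steady parallel flows is again one. So the cutoff adds an error that tends to zero in $L^\infty H^3$ as $\ell\to\infty$. Fix $\ell$ so that this error is at most $\delta^5$. If $0\le\nu\le\nu_0(\delta,\ell)$, then $\widetilde W$ also solves \eqref{NS} up to $O(\delta^5)$.

Mollify $\widetilde W(1/k)$ with an error at most $\delta^5$ in $H^3$. Let $\widetilde W+w$ be the local $C^\infty$ solution of \eqref{NS} with these data; we allow $\nu=0$. Put
\[
E=\sum_{j\le3}\delta^{2j}\int\big(\kappa|\nabla^jq|^2+|\nabla^j(w_1,w_2)|^2\big)dx .
\]
Suppose that $\|w\|_{H^3}\le\delta$. In the symmetric hyperbolic energy estimate, each factor $\delta^{-j}$ from $\nabla^{1+j}\widetilde W$ is compensated by the weights. In the viscous terms we integrate by parts once. The principal part controls $\nu\|\nabla(w_1,w_2)\|_{H^3}^2$, and the rest is at most $C_\delta\nu\|\nabla(w_1,w_2)\|_{H^3}\|w\|_{H^3}$. Hence
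\[
E'\le(C+C_\delta\nu)E+C\delta^{10},
\]
with $C$ independent of $\delta$. After decreasing $\nu_0$ we get $E\le C\delta^{10}$, and so $\|w\|_{H^3}\le C\delta^2$. For small $\delta$ this closes the bootstrap. The solution thus exists and is smooth on $I'$, and we choose $\delta$ so that $|w|+|W_\delta-W|\le1/k$.

Translate time by $1/k$. For $\nu=0$ we obtain $(\rho^k,u^k)$. Properties (i) and (ii) follow from Proposition~\ref{hydro}, since the cutoff only moves the data toward $\hat W$. The uniform convergence in (iii) follows from Proposition~\ref{hydro}(a) with $F=1$, since the hydrostatic density does not depend on $y$. The weak convergence follows by averaging over the period $2\eps\to0$. This proves Theorem~\ref{thm1}.

The viscous solutions satisfy the same bounds, and their gradients are bounded in $L^\infty_tL^2_x$ by a constant $C_k$. Choose $\nu_k\downarrow0$ below the thresholds $\nu_0$, with $\nu_k(kC_k^2+C_k)\le1/k$. For $\nu_{k+1}<\nu\le\nu_k$ use the $k$-th data, and put $T_\nu=k$. This gives (i)--(iii) and \eqref{nodiss}. Finally, \eqref{gap} follows from (iii), with $R_*$ larger than all wave speeds and
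\[
c_*=\int_\R\operatorname{dist}\big(\bar\rho(\zeta),\{\rho_-,\rho_+\}\big)^2d\zeta>0 .
\]
This proves Theorem~\ref{thm2}. \qed

\appendix
\section{The threshold for shallow water}\label{a:sw}
We prove Lemma~\ref{fans} for $\gamma=2$ with $M_2=2$, using the classical Riemann invariants of the Benney reductions \cite{GT}. Here $h=c^2=2\rho$. Let
\[
\Lambda(z)=z+\sum_i\frac{2n_i}{z-v_i},
\]
and let $\mathcal U$ be the set of states with $n_i>0$ and $v_1>v_2$ for which $\Lambda'>0$ somewhere in $(v_2,v_1)$. On $\mathcal U$ the function $\Lambda$ has four simple critical points $\zeta_1<v_2<\zeta_2<\zeta_3<v_1<\zeta_4$. They are the roots of $S_2=R'$. The critical values satisfy $r_1<r_2<r_3<r_4$, because $\Lambda$ increases on $(\zeta_2,\zeta_3)$ and has degree three.

The map from $\mathcal U$ to increasing quadruples $(r_j)$ is a local diffeomorphism. Indeed, a nonzero variation of $\Lambda$ has a numerator of degree at most three, so it cannot vanish at all four critical points. The map is also proper. To see this, note that
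\[
r_4\ge v_1+2\sqrt{2n_1},\qquad r_1\le v_2-2\sqrt{2n_2},\qquad r_3-r_2\le\zeta_3-\zeta_2\le v_1-v_2-\sqrt{2n_1}-\sqrt{2n_2}.
\]
If $(r_j)$ stays in a compact set, the state is therefore bounded and $\zeta_3-\zeta_2$ is bounded below. Moreover $n_1\to0$ would force $r_4-r_3\to0$, and $n_2\to0$ would force $r_2-r_1\to0$. So the map is onto, and by \eqref{strong} we can choose the middle state with
\[
(r_1,r_2,r_3,r_4)=(u_+-2c_+,\ u_++2c_+,\ u_--2c_-,\ u_-+2c_-).
\]

Fix $z\in(\zeta_2,\zeta_3)$ and follow the wave $\zeta=\zeta_3$ with $h$ decreasing. Then $n_1,n_2,v_2$ decrease, while $v_1$ and $\zeta$ increase. So $\Lambda'(z)$ increases. This keeps the state in $\mathcal U$ and gives the last inequality in \eqref{fanprop}. Also, $n_2$ is bounded below by \eqref{sw}, and $2n_2/(\zeta-v_2)^2$ decreases from a value less than $1$. As in the proof of Lemma~\ref{fans}, the wave reaches $n_1=0$ smoothly, with $\dot h=0$ there.

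By \eqref{sw}, $d\Lambda(z')=\Lambda'(z')\,dh/(z'-\zeta)$ for fixed $z'$. So $r_1$ and $r_2$ are constant along the wave. At the end they equal $v_2\mp2c(n_2)$, which identifies the end state. Finally, \eqref{hdot} and $S_5^2\le S_4S_6$ give
\[
3S_4\ddot h\le-6S_4+\frac{20S_5^2}{3S_6}\le\frac23S_4 ,
\]
so $\ddot h\le2/9<1/4$. \qed

\section{Proof of Lemma~\ref{HF}}\label{a:HF}
In this appendix $\nabla$ is the space-time gradient. We write $O(1)$ for a coefficient that is bounded uniformly in $\eps$, together with the fixed number of derivatives needed below. This determines $d$. Let $D^{-1}$ be integration along trajectories from $t=-6$, and put
\[
\cB=\cB(s)=\|Lw\|_{H^m(Q_s)}+\|w\|_{H^{m-1}(Q_s)}+\|b\|_{m+1}\|w\|_{L^\infty(Q_s)} .
\]
We first prove that, for $0<\delta\le1$,
\begin{equation}\label{B1}
\|D^{-1}\nabla^mw\|_{L^2(Q_s)}\le K\cB,\qquad\|w\|_{H^{m-1/2}(Q_{s-\delta})}\le K\delta^{-11}\cB .
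\end{equation}

Put $z=\eps w_2$ and $\bw=(q,w_1,z)$, and divide the last equation by $\eps$. Since $h_y=O(\eps^2)$, the operator $L$ becomes $\cL+O(1)$, where
\[
\cL\bw=\big(\kappa Dq+\partial_xw_1+\eps^{-1}z_y,\ \ Dw_1+q_x+\eps^{-1}U_yz,\ \ Dz+\eps^{-1}q_y\big).
\]
Let $\partial$ denote a tangential derivative, that is $\partial_t$ or $\partial_x$. The singular first-order terms of $\cL$ have constant coefficients. Products $\nabla^ib\,\nabla^{m+1-i}w$ with $i\ge2$ are bounded in $L^2$ by $C\cB$, by the Gagliardo--Nirenberg inequalities. Hence
\begin{equation}\label{B2}
\cL\partial^m\bw=O(1)\nabla^m\bw+O_{L^2}(K\cB),\qquad\cL\partial^{m-1}\bw=O_{L^2}(K\cB).
\end{equation}

\step{Step 1: Vorticity and normal derivatives.}
Let $\omega=\partial_yw_1-\eps z_x$ and $\omega_W=U_y-\eps^2V_x$. From \eqref{L},
\[
D\omega+(U_x+V_y)\omega+(\omega_Ww_1)_x+(\omega_Ww_2)_y=\partial_y(Lw)_1-\partial_x(Lw)_2 .
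\]
We eliminate the divergence of $(w_1,w_2)$ by the mass equation. Then $\omega-\omega_W\kappa q$ solves a transport equation whose source involves $Lw$, $\nabla Lw$ and $w$, but not $\nabla w$. Gronwall's inequality gives
\begin{equation}\label{B3}
\|\omega\|_{H^{m-1}(Q_s)}\le K\cB .
\end{equation}
The equations express $q_y$, $z_y$ and $\partial_yw_1-\omega$ as $\eps O(1)\nabla\bw$, plus terms in $\bw$ and $Lw$. We differentiate $m-1$ times and solve for the derivatives that contain $\partial_y$. For small $\eps$ this gives
\begin{equation}\label{B4}
\nabla^m\bw=O(1)\partial^m\bw+O_{L^2}(K\cB).
\end{equation}

\step{Step 2: An elliptic estimate.}
Let $\mathcal R=(\eps^{-3}+D)^{-1}$, solved forward in time. On $L^2(Q_s)$ we have $\|\mathcal R\|\le C\eps^3$ and $\|\mathcal RD\|\le C$. By \eqref{comm},
\[
\|[\nabla_{x,y},\mathcal R]f\|\le C\eps^3\|\nabla_{x,y}\mathcal Rf\|.
\]
Apply $\mathcal R$ to the second equation of \eqref{B2} and to $\partial^{m-1}\omega$. Put $\mathbf y=\mathcal R\partial^{m-1}\bw$, and consider derivatives with respect to $(\partial_x,\eps^{-1}\partial_y)$. We find that the gradient of the first component of $\mathbf y$, and the divergence and curl of the other two, are bounded in $L^2$ by $K\cB+C\eps^2\|\nabla_{x,y}\mathbf y\|$. In a flat channel, a tangent vector field satisfies $\|\text{gradient}\|^2=\|\text{divergence}\|^2+\|\text{curl}\|^2$. Hence $\|\nabla_{x,y}\mathbf y\|\le K\cB$.

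Now use $\partial_t=D-U\partial_x-V\partial_y$ and $D^{-1}=(1+\eps^{-3}D^{-1})\mathcal R$. Together with \eqref{B4} and $\|D^{-1}(O(1)f)\|\le C\|D^{-1}f\|$, this gives the first bound in \eqref{B1}. In particular
\begin{equation}\label{B5}
|(s-t)_+\nabla^m\bw|_{-1}\le K\cB .
\end{equation}

\step{Step 3: Wave action.}
A sound wave in a shear flow conserves its action, which is its energy divided by its intrinsic frequency \cite{BG}. We therefore use the multiplier $S=a(-iD)$, where $a(\tau)=(1+\tau^2)^{-1/2}$. Let $\langle\cdot,\cdot\rangle$ be the scalar product for $dx\,dy\,dt$. We claim that every $\bw$ with compact support in time, and with $z=0$ on the walls, satisfies
\begin{equation}\label{B6}
|\langle\cL\bw,S\bw\rangle|\le C|\bw|^2_{-1/2}+K\big(|\bw|_{-1}^2+|\cL\bw|^2_{-1}\big).
\end{equation}
We use the pseudodifferential calculus in $t$, with $\alpha$ as a parameter. The terms containing $D$ give an operator of order $0$ with imaginary symbol, so they are $O(|\bw|_{-1/2}^2)$. After integration by parts the other terms are
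\[
\langle q_x,(S-S^*)w_1\rangle+\langle\eps^{-1}q_y,(S-S^*)z\rangle-\langle w_1,[\partial_x,S]q\rangle-\eps^{-1}\langle z,[\partial_y,S]q\rangle+\eps^{-1}\langle U_yz,Sw_1\rangle .
\]
Here $S-S^*$ has order $-2$. By \eqref{comm},
\[
[\partial_y,S]=-ia'(-iD)(U_y\partial_x+V_y\partial_y),
\]
up to operators of order $-3$ applied to $\partial_x$ and $\partial_y$. The same holds for $[\partial_x,S]$, with $U_x,V_x$. We substitute
\[
q_x=-Dw_1-\eps^{-1}U_yz+(\cL\bw)_1,\qquad\eps^{-1}q_y=-Dz+(\cL\bw)_2 .
\]
Each resulting term either has order $-1$ and a coefficient $O(1)$, or has order at most $-2$, with one exception:
\[
\eps^{-1}\big\langle U_yz,\,(a+\tau a')(-iD)\,w_1\big\rangle .
\]
But $a+\tau a'=(1+\tau^2)^{-3/2}$ has order $-3$. This proves \eqref{B6}.

Apply \eqref{B6} to $\chi\partial^m\bw$, with $\chi=e^{-\beta t}(s-t)_+^{10}$. We have $-\chi\chi'=\beta\chi^2+\chi_1^2$, where $\chi_1\in C^9$. With $\mathsf A=\operatorname{diag}(\kappa,1,1)$, G\aa rding's inequality and \eqref{B5} give
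\[
-\langle\chi'\mathsf A\partial^m\bw,S\chi\partial^m\bw\rangle\ge C^{-1}\beta|\chi\partial^m\bw|_{-1/2}^2-C_\beta K\cB^2 .
\]
Summing over the tangential derivatives, and using \eqref{B2}, \eqref{B4} and \eqref{B5}, we get
\[
\beta|\chi\nabla^m\bw|^2_{-1/2}\le C|\chi\nabla^m\bw|^2_{-1/2}+C_\beta K\cB^2 .
\]
Here $C$ is independent of $\beta$ and $\eps$, and we fix $\beta=2C$. Then $\chi\nabla^{m-1}\bw$ is bounded by $K\cB$ in $H^1_\alpha H_t^{-1/2}\cap L^2_\alpha H_t^{1/2}$. By interpolation this space embeds in $H^{1/2}$. This proves \eqref{B1}.

\step{Step 4: Proof of (a).}
Let $X(s)=\|w\|_{H^{m-1/2}(Q_s)}$, and let $Y$ be the bracket on the right side of (a). In \eqref{B1} we interpolate the $H^{m-1}$ norm between $H^{m-1/2}$ and $H^{-n}$. For $s\le s_1<s_2\le s+1$ we obtain
\[
X(s_1)\le\tfrac12X(s_2)+K(s_2-s_1)^{-C}Y .
\]
Iterating along a geometric sequence of gaps with ratio close to $1$ gives $X(s)\le KY$. For $m=3$, the last term of $\cB$ is bounded by the second, so it can be dropped.

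\step{Step 5: Proof of (b).}
Let $G=-L^*\Psi$ and put $w=(D\phi,\ D\xi-\Xi U,\ D\eta-\Xi V)$. Its last two components are those of the commutator $[D,\Xi]$. We have
\[
Dw_1+w_1U_x+w_2U_y=D^2\xi-\Xi(DU),\qquad\dv_\rho[D,\Xi]=D\dv_\rho\Xi-\Xi\,\cE_0(W),
\]
and the analogous identity for $w_2$. Also $(DU)_y-\eps^2(DV)_x=\partial_y\cE_1-\partial_x\cE_2$. Comparing with \eqref{second}, we find
\[
Lw-\mathsf R_1w=DG+O(1)G+\mathsf R_2\Psi,\qquad\mathsf R_1,\mathsf R_2=\eps^NO(1).
\]
For large $N$, the bounds \eqref{B1} with $m=4$ also hold for $L-\mathsf R_1$. Indeed, $\mathsf R_1$ is an $O(1)$ term in \eqref{B2}. In \eqref{B3} it adds $K\eps^N\|D^{-1}\nabla^mw\|$, which is absorbed at the end of Step~2.

We apply these bounds backward in time, on the regions $\{t>s\}$. Since $D\Psi=w+O(1)\Psi$, Gronwall's inequality and \eqref{B1} give $\|\Psi\|_4\le K\cB$. So for large $N$ the term $\mathsf R_2\Psi$ is absorbed too, and
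\[
\cB\le C\big(\|G\|_5+\|w\|_3\big).
\]
Also $\|w\|_0\le C\|\Psi\|_1$ and $\|\Psi\|_2\le C\|w\|_2$. Interpolation therefore gives $\|w\|_3\le\delta\|w\|_{7/2}+C\delta^{-C}\|\Psi\|_{-n}$ for $0<\delta\le1$. The iteration of Step~4 now bounds $\|w\|_{H^3(t>-4)}$, and hence $\|\Psi\|_{H^4(t>-4)}$, as claimed. \qed

\section{Proof of Lemma~\ref{layer}}\label{a:layer}
We use an inviscid version of the weak boundary layer expansion for slip walls \cite{IS}. Write $(x,y)$ for $(x_1,x_2)$ and $W=(h,u,v)$. We describe the wall $y=0$; the other wall is treated in the same way. Fix a large integer $M$ and look for
\[
W+\sum_{j=1}^M\delta^j\big(W_j(t,x,y)+\widetilde W_j(t,x,z)\big),\qquad z=y/\delta,
\]
with $\widetilde W_j$ compactly supported in $z\ge0$. We expand the outer terms in Taylor series at $y=0$ and collect powers of $\delta$. At stage $j$ we proceed in the following order.
\begin{enumerate}
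\item The mass and normal momentum equations at order $\delta^{j-1}$ give $\partial_z\tilde v_j$ and $\partial_z\tilde h_j$ in terms of earlier stages. We integrate from $z=\infty$.
\item $W_j$ solves the Euler equations linearized at $W$, with a source from earlier stages and with $v_j=-\tilde v_j$ on the wall. We lift the boundary value, extend the source from $I'$ to $I$ so that it vanishes near the left endpoint, and solve forward. For $j=1$ we have $\tilde v_1=\tilde h_1=0$ and $W_1=0$.
\item The tangential momentum equation at order $\delta^j$ is
\[
\big(\partial_t+u|_{y=0}\,\partial_x+z\,v_y|_{y=0}\,\partial_z+u_x|_{y=0}\big)\tilde u_j=\text{known terms with compact support in }z .
\]
The coefficient of $\delta^{j-1}$ in the vorticity is $\partial_z\tilde u_j$ plus known terms. We choose compactly supported data for $\tilde u_j$ at $t=1/k$ so that this coefficient vanishes for $0\le z\le1$.
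\end{enumerate}
Each stage uses finitely many derivatives, so all of them are possible if $l$ is large. Near $x=\pm\infty$ the construction only changes the profile of the limiting parallel flow, up to terms in a high Sobolev space. So all errors below are square integrable.

The sum is within $O(\delta)$ of $W$ and satisfies the derivative bounds of the lemma. It solves \eqref{Euler} in the channel up to $O(\delta^M)$, with each derivative of the error costing a factor $\delta^{-1}$. Vorticity divided by density is transported up to such an error, and $|v|\le Cy$. Hence, for all $t\in I'$, the vorticity is $O(\delta^{M-1})$ on $0\le y\le\delta/C$, with the same cost for derivatives.

It remains to check the reflection. Near the wall, the mass equation, the normal momentum equation and the equation $u_y=v_x$ can be solved for $\partial_y(h,u,v)$, because $\kappa v^2\ne1$. So they determine the Taylor coefficients at $y=0$ from the trace. These equations are invariant under $(y,v)\mapsto(-y,-v)$, and so is the trace. Therefore the Taylor coefficients of the wrong parity, up to order $10$, are $O(\delta^{M-C})$ together with a fixed number of tangential derivatives. Here $C$ does not depend on $M$. We subtract the corresponding monomials, multiplied by a fixed cutoff in $y$, and reflect. The resulting function $W_\delta$ is of class $C^{10}$, and it has the stated properties if $M$ is large. \qed

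\end{document}
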